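\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\H{\mathbb{H}}
\def\V{\mathcal{V}}
\def\I{\mathcal{I}}
\def\PP{\mathcal{P}}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\title{On the Nullstellensatz for finitely many equations in non-commuting variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a division algebra of finite dimension over its center $k$. We prove that the Nullstellensatz holds in all finitely presented algebras $D\langle x_1,\dotsc,x_n\rangle/(g_1,\dotsc,g_m)$ if and only if $k$ has infinite transcendence degree over its prime field. Thus it holds over the real quaternions and fails over the rational ones. For $D=k$ this settles, over every field, Amitsur's question whether the Jacobson radical of a finitely presented algebra is nil. Whenever counterexamples exist, they can be defined by homogeneous quadratic relations. The main step is a proof that the corners $eRe$ of finitely presented algebras are exactly the recursively presented algebras.
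\end{abstract}

\section{Introduction}

Let $D$ be a division algebra of finite dimension over its center $k$. Let $D\langle x_1,\dotsc,x_n\rangle$ be the ring of polynomials whose variables commute with the coefficients, but not with each other. A \emph{finitely presented $D$-algebra} is a quotient
$$R=D\langle x_1,\dotsc,x_n\rangle/(g_1,\dotsc,g_m)$$
by a finitely generated two-sided ideal. It is \emph{quadratic} if the $g_i$ can be taken homogeneous of degree two.

One such algebra is the ring $\H[x_1,\dotsc,x_n]$ of central polynomials over the real quaternions. For a left ideal $I$ of this ring, the following is known.
\begin{enumerate}
\item Alon and Paran \cite{AP21} showed that the maximal left ideals containing $I$ correspond to the zeros of $I$ in $\H^n$ with commuting coordinates, and they proved a strong Nullstellensatz for these zeros.
\item In \cite{AP24} they showed that a polynomial vanishing at these zeros vanishes at all the zeros of $I$ in $\H^n$, as conjectured by Gori, Sarfatti and Vlacci \cite{GSV}. This does not extend to all division algebras \cite{ACP}.
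\item Aryapoor \cite{Ar} showed that $f$ vanishes at these zeros if and only if for each $a\in\H$ there is an $N$ with $(af)^N\in I+I(af)+\dotsb+I(af)^N$.
\end{enumerate}
Cimpri\v{c} and Sch\"otz \cite{CS} have since obtained a one-sided Nullstellensatz for central polynomials over any finite-dimensional algebra. In all these results the variables commute. We ask what happens when the equations $x_ix_j=x_jx_i$ are replaced by an arbitrary finite system.

The first item tells us what the zeros should be. A \emph{point} of $R$ is a pair $(M,v)$, where $M$ is a simple left $R$-module and $0\neq v\in M$. In other words, it is an irreducible solution of $g_1=\dotsb=g_m=0$ in $D$-linear operators, together with a vector. An element $f$ \emph{vanishes} at this point if $fv=0$. For a left ideal $I$, let $\V(I)$ consist of the points at which $I$ vanishes, and let $\I(\V(I))$ be the set of elements vanishing on $\V(I)$. This set is the intersection of the maximal left ideals containing $I$, so for $\H[x_1,\dotsc,x_n]$ it is the vanishing ideal studied in \cite{AP21,AP24}. Following the third item, put
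$$\rad(I)=\Big\{f\in R \;\Big|\; \text{for all } a\in R \text{ there is } N\geq1 \text{ with } (af)^N\in \sum_{j=0}^N I(af)^j\Big\}.$$
In a commutative ring this is the usual radical. We say that \emph{the Nullstellensatz holds in $R$} if $\I(\V(I))=\rad(I)$ for every finitely generated left ideal $I$.

The case $I=0$ is an old problem. Here $\I(\V(0))$ is the Jacobson radical $J(R)$, and the Nullstellensatz says that $J(R)$ is nil. Amitsur \cite{Am} proved this for finitely generated algebras over uncountable fields. Beidar \cite{Be} showed that over countable fields it can fail when infinitely many relations are allowed. The question whether it holds for \emph{finitely presented} algebras is attributed to Amitsur (see the survey \cite{Sm06}), and as far as we know it has remained open. Our main result answers it over every field.

\begin{thm}\label{thm:main}
Let $D$ be a division algebra of finite dimension over its center $k$. The following are equivalent:
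\begin{enumerate}
\item The field $k$ has infinite transcendence degree over its prime field.
\item The Nullstellensatz holds in every finitely presented $D$-algebra.
\item The Jacobson radical of every finitely presented $D$-algebra is nil.
\item The Jacobson radical of every quadratic $D$-algebra is nil.
\end{enumerate}
\end{thm}

\begin{cor}
Over $\Q$, over $\overline{\Q}$ and over every finite field, there is a finitely presented graded algebra whose Jacobson radical is not nil. The Nullstellensatz holds in all finitely presented algebras over $\H$, but not in all finitely presented algebras over the quaternions with real algebraic coordinates.
\end{cor}

The last contrast is invisible to central polynomials, since maximal left ideals correspond to commuting points over the quaternions of any real closed field \cite[Section 4]{Pa}.

The implication $(1)\Rightarrow(2)$ is an adaptation of Amitsur's argument. The substance of the theorem is $(4)\Rightarrow(1)$, which rests on the following result. Recursive presentations are defined in Section \ref{sec:prelim}, and they may have infinitely many generators.

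\begin{thm}\label{thm:corner}
Let $k$ be a field. A nonzero $k$-algebra is isomorphic to $eRe$, for some finitely presented $k$-algebra $R$ and some idempotent $e\in R$, if and only if it is recursively presented.
\end{thm}

Belyaev \cite{Bel} proved an analogue of Higman's embedding theorem, by which recursively presented algebras are \emph{subalgebras} of finitely presented ones. A subalgebra need not retain any information on the radical, whereas a corner does. Realizing a countable algebra as a corner of a \emph{finitely generated} algebra is the idea behind Beidar's example and its descendants \cite{Bell,AAJZ}. Theorem \ref{thm:corner} achieves this with finitely many relations.

It also shows that the positive part of Theorem \ref{thm:main} cannot be improved in two natural directions, even over $\mathbb{C}$ or $\H$.

\begin{thm}\label{thm:limits}
\begin{enumerate}
\item Over every field there is a quadratic algebra with a nil ideal that is not locally nilpotent.
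\item For each prime field $k_0$ there are a finitely presented $k_0$-algebra $R$ and a computable sequence $r_0,r_1,\dotsc$ in $R$ with the following property. For every division ring $D\supseteq k_0$, we have $r_n\in J(D\otimes_{k_0}R)$ if and only if the $n$-th Turing machine halts on every input.
\end{enumerate}
\end{thm}

The set of such $n$ is not recursively enumerable \cite{Ro}. Hence vanishing at all points cannot in general be characterized by a finite, mechanically checkable certificate, such as Hilbert's identity $f^N=\sum h_ig_i$.

The proofs go as follows. Finitely many relations between shift operators produce an idempotent $e$ and elements $v_\nu\in Re$ indexed by $\N^d$. We regard $\nu$ as the contents of $d$ registers. Each loop of a program acting on the registers costs one generator and two relations. Once a program listing the relations of an algebra $A$ is in place, a single equation between operators imposes all of them on $eRe$. We apply this to an algebra $A$ for which $J(A[z])$ is not nil. Finally we homogenize with respect to $z$ and obtain a quadratic algebra.

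Section \ref{sec:prelim} collects background and gives a small explicit counterexample. Theorem \ref{thm:corner} is proved in Section \ref{sec:corners}. In Section \ref{sec:pencils} we construct the algebras to which it is applied, and in Section \ref{sec:proof} we deduce Theorems \ref{thm:main} and \ref{thm:limits}.

\section{Preliminaries}\label{sec:prelim}

Algebras are associative and unital, and $\N$ contains $0$. The variables of a polynomial ring $R[z]$ or $R[z,t]$ are central. We use two standard facts about the radical.

\begin{lemma}\label{lem:radical}
Let $R$ be an algebra over a field $k$.
\begin{enumerate}
\item If $e\in R$ is an idempotent, then $J(eRe)=eRe\cap J(R)$.
\item If every finite subset of a $k$-algebra $B$ lies in a finite-dimensional subalgebra, then $J(R)\subseteq J(B\otimes_kR)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is \cite[(21.10)]{Lam}. For finite-dimensional $B$, the second follows from \cite[(5.7)]{Lam}. In general, each element $u$ of the ideal $B\otimes J(R)$ lies in $B_1\otimes J(R)$ for a finite-dimensional subalgebra $B_1$, so $1-u$ is invertible.
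\end{proof}

A field that is finitely generated over its prime field is computable, with its elements written as rational expressions in the generators. This gives meaning to the following definition.

\begin{defi}
A $k$-algebra is recursively presented if it has a presentation with generators $a_0,a_1,\dotsc$ and a recursively enumerable set of relations, all of whose coefficients lie in one finitely generated subfield $k_0\subseteq k$.
\end{defi}

Recall that every nonempty recursively enumerable subset of $\N^4$ has the form $\{(f_1(n),\dotsc,f_4(n))\mid n\in\N\}$ with primitive recursive $f_i$. By a theorem of Meyer and Ritchie \cite{MR}, every primitive recursive function is computed by a \emph{loop program}. Such a program uses finitely many registers. It is built from the instructions $X:=0$, $X:=X+1$ and $X:=Y$ by concatenation, and by the construct ``repeat a given program as many times as the present value of $X$''.

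We need this theorem in the following form. Let $\varepsilon_1,\dotsc,\varepsilon_d$ be the standard basis of $\N^d$, and let $\sigma_i(\nu)=\nu+\varepsilon_i$. For a map $\varphi:\N^d\to\N^d$, define its \emph{iteration along $i$} by
$$\varphi^{(i)}(\nu)=\varphi^{\nu_i}(\nu-\nu_i\varepsilon_i).$$
Thus we empty the $i$-th register and then apply $\varphi$ exactly $\nu_i$ times. Let $\PP_d$ be the smallest set of maps that contains the identity and the $\sigma_i$, and is closed under composition and iteration.

\begin{lemma}\label{lem:loops}
Let $f,g:\N\to\N$ be primitive recursive. For all large $d$, the map $\nu\mapsto(f(\nu_1),g(\nu_1),0,\dotsc,0)$ belongs to $\PP_d$.
\end{lemma}
\begin{proof}
The map $\mathrm{id}^{(i)}$ empties register $i$. For $i\neq j$, the map $(\sigma_i\sigma_j)^{(i)}\circ\mathrm{id}^{(j)}$ copies register $i$ to register $j$. To repeat $\varphi$ according to the value of a register, copy that value to a register $m$ not used by $\varphi$, and apply $\varphi^{(m)}$. So every loop program is simulated in $\PP_d$ for large $d$. Now empty all registers but the first, and run programs for $f$ and $g$ on disjoint sets of fresh registers. Copy the results to the first two registers and empty the rest.
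\end{proof}

Before the general construction, we give a counterexample to Amitsur's question that can be checked by hand. It will not be used later. Inverting one operator in order to invert infinitely many scalars is in the spirit of Irving's algebras with large centers \cite{Ir}.

\begin{ex}
Let $k$ be a finite field. Let $R$ be generated by $q,x,y,h,w$, where $q$ is central and, with $e=1-yx$,
$$xy=1,\qquad hy=qyh,\qquad he=qe,\qquad w(1-h)=1.$$
Then $e^2=e$, $xe=ey=0$ and $hy^ne=q^{n+1}y^ne$. It follows that $(1-q^{n+1})wy^ne=y^ne$. Multiplying by $ex^n$, we see that $(1-q^{n+1})e$ is a unit of $eRe$. Every irreducible polynomial of $k[q]$ that is prime to $q$ divides some $1-q^{n+1}$. So we get a homomorphism from the local ring $O=k[q]_{(q)}$ to $eRe$.

It is surjective, because $\sum_ny^neO$ is stable under the five generators and therefore equals $Re$. It is injective, because $R$ acts on the free $O$-module with basis $u_0,u_1,\dotsc$ by
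$$yu_n=u_{n+1},\quad xu_n=u_{n-1},\quad hu_n=q^{n+1}u_n,\quad wu_n=(1-q^{n+1})^{-1}u_n,$$
where $u_{-1}=0$. By Lemma \ref{lem:radical}, $qe$ lies in $J(R)$, and it is not nilpotent.
\end{ex}

\section{Corners of finitely presented algebras}\label{sec:corners}

We first bring a recursive presentation to a standard form.

\begin{lemma}\label{lem:normal}
Let $A$ be a recursively presented $k$-algebra. There are $\gamma_1,\dotsc,\gamma_l\in k$ and primitive recursive functions $f_1,\dotsc,f_4$ such that $A$ is presented by generators $b_0,b_1,\dotsc$ and relations
\begin{equation}\label{eq:normal}
b_0=1,\qquad b_i=\gamma_i\ \ (1\leq i\leq l),\qquad b_{f_1(n)}b_{f_2(n)}+b_{f_3(n)}=b_{f_4(n)}\ \ (n\in\N).
\end{equation}
Moreover, each original generator $a_j$ equals $b_{n(j)}$, with $n(j)$ computable.
\end{lemma}
\begin{proof}
Let $\gamma_1,\dotsc,\gamma_l$ generate the field $k_0$. Let $\Phi$ be the free ring on symbols $c_1,\dotsc,c_l,a_0,a_1,\dotsc$, and let $\pi:\Phi\to A$ send $c_i$ to $\gamma_i$ and $a_j$ to $a_j$. An element of $\Phi$ lies in $\ker\pi$ if and only if its image lies in the ideal of relations over $k_0$. Hence $\ker\pi$ is recursively enumerable.

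List the elements of $\Phi$ effectively and without repetition as $\phi_0,\phi_1,\dotsc$, starting with $1,c_1,\dotsc,c_l$. Put $b_n=\pi(\phi_n)$. The set of quadruples $(i,j,p,q)$ with $b_ib_j+b_p=b_q$ is nonempty and recursively enumerable. Let $f_1,\dotsc,f_4$ enumerate it.

Let $B$ be the $k$-algebra presented by (\ref{eq:normal}), with its generators renamed $b_n'$. There is a homomorphism $B\to A$ with $b_n'\mapsto b_n$. Consider the map $\Phi\to B$ given by $\phi_n\mapsto b_n'$. The quadruples with $i=0$ show that it is additive and that it kills $\ker\pi$. The quadruples with $\phi_p=0$ show that it is multiplicative. It sends $1$ to $1$ and $c_i$ to $\gamma_i$. After its denominators are cleared, each defining relation of $A$ comes from an element of $\ker\pi$. So the images of the $a_j$ in $B$ satisfy these relations. This gives a homomorphism $A\to B$ with $b_n\mapsto b_n'$, inverse to the first.
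\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corner}]
Suppose first that $R$ is finitely presented and $e\in R$ is an idempotent. Write $R=k\otimes_{k_0}R_0$, where $k_0$ is a finitely generated field, $R_0$ is finitely presented over $k_0$, and $e\in R_0$. The algebra $eR_0e$ is spanned by the elements $ewe$, where $w$ runs over the words in the generators. The set of all relations between these elements is recursively enumerable. Thus $eRe=k\otimes_{k_0}eR_0e$ is recursively presented.

Conversely, let $A$ be presented by (\ref{eq:normal}). By Lemma \ref{lem:loops}, for some $d\geq2$ the set $\PP_d$ contains the maps
\begin{align*}
\psi_1(\nu)&=(f_2(\nu_1),f_1(\nu_1),0,\dotsc,0),\\
\psi_2(\nu)&=(f_3(\nu_1),0,0,\dotsc,0),\\
\psi_3(\nu)&=(f_4(\nu_1),0,0,\dotsc,0).
\end{align*}
Fix expressions for these three maps in terms of $\mathrm{id}$, the $\sigma_i$, composition and iteration.

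The generators of $R$ are $x_1,y_1,\dotsc,x_d,y_d$, an element $T$, and an element $W_{\varphi,i}$ for each of the finitely many iterations $\varphi^{(i)}$ in the chosen expressions. To each subexpression $\varphi$ we attach a monomial $[\varphi]$ by the rules
$$[\mathrm{id}]=1,\qquad[\sigma_i]=y_i,\qquad[\varphi\circ\varphi']=[\varphi][\varphi'],\qquad[\varphi^{(i)}]=W_{\varphi,i}.$$
Write $e_i=1-y_ix_i$, $e=e_1\dotsm e_d$ and $\beta_j=Ty_1^je$. The relations of $R$ are the following.
\begin{itemize}
\item[(R1)] $x_iy_i=1$, and $x_i,y_i$ commute with $x_j,y_j$ for $i\neq j$.
\item[(R2)] $W_{\varphi,i}\,e_i=e_i$ and $W_{\varphi,i}\,y_i=[\varphi]\,W_{\varphi,i}$.
\item[(R3)] $Te_2=eTe_2$, $\ Ty_2=y_1T$, and $Ty_i=0$ for $3\leq i\leq d$.
\item[(R4)] $\beta_0=e$, $\ \beta_i=\gamma_ie$ for $1\leq i\leq l$, and $T^2[\psi_1]+T[\psi_2]=T[\psi_3]$.
\end{itemize}
There are finitely many of them. We show that $eRe\cong A$.

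For $\nu\in\N^d$ put $v_\nu=y_1^{\nu_1}\dotsm y_d^{\nu_d}e$. By (R1), the $e_i$ are commuting idempotents with $x_ie_i=e_iy_i=0$. Hence $e$ is an idempotent, and $ev_\nu=0$ for $\nu\neq0$. We have $y_iv_\nu=v_{\nu+\varepsilon_i}$. If $\nu_i>0$ then $x_iv_\nu=v_{\nu-\varepsilon_i}$, while if $\nu_i=0$ then $x_iv_\nu=0$ and $e_iv_\nu=v_\nu$.

Next we claim that every subexpression $\varphi$ satisfies
\begin{equation}\label{eq:program}
[\varphi]\,v_\nu=v_{\varphi(\nu)}.
\end{equation}
We use induction on the expression, and only iteration requires an argument. Put $\nu'=\nu-\nu_i\varepsilon_i$. By (R2) and the induction hypothesis,
$$W_{\varphi,i}\,v_\nu=W_{\varphi,i}\,y_i^{\nu_i}v_{\nu'}=[\varphi]^{\nu_i}W_{\varphi,i}\,e_iv_{\nu'}=[\varphi]^{\nu_i}v_{\nu'}=v_{\varphi^{(i)}(\nu)}.$$

Since $y_1^je=e_2y_1^je$, the first relation in (R3) shows that $\beta_j\in eRe$. The other relations in (R3) give
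\begin{equation}\label{eq:pop}
Tv_\nu=\begin{cases}v_{(\nu_2,0,\dotsc,0)}\,\beta_{\nu_1}&\text{if }\nu_3=\dotsb=\nu_d=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
In particular, $T^2v_{(j,i,0,\dotsc,0)}=\beta_i\beta_j$. Multiply the last relation in (R4) on the right by $v_{(n,0,\dotsc,0)}$. By (\ref{eq:program}) and (\ref{eq:pop}) we obtain
$$\beta_{f_1(n)}\beta_{f_2(n)}+\beta_{f_3(n)}=\beta_{f_4(n)}\qquad\text{for all }n\in\N.$$
So the $\beta_j$ satisfy (\ref{eq:normal}) in the algebra $eRe$, and there is a homomorphism $\theta:A\to eRe$ with $\theta(b_j)=\beta_j$.

The formulas above show that the subspace $\sum_\nu v_\nu\theta(A)$ of $Re$ is stable under left multiplication by every generator of $R$. It contains $e$, so it equals $Re$. Multiplying on the left by $e$, we get $eRe=\theta(A)$.

It remains to prove that $\theta$ is injective. Let $M$ be the free right $A$-module with basis $(u_\nu)_{\nu\in\N^d}$. Define $A$-linear operators on $M$ by
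$$y_iu_\nu=u_{\nu+\varepsilon_i},\qquad x_iu_\nu=u_{\nu-\varepsilon_i},\qquad W_{\varphi,i}\,u_\nu=u_{\varphi^{(i)}(\nu)},$$
where $x_iu_\nu=0$ if $\nu_i=0$. Let $Tu_\nu=u_{(\nu_2,0,\dotsc,0)}b_{\nu_1}$ if $\nu_3=\dotsb=\nu_d=0$, and $Tu_\nu=0$ otherwise.

Then $e_i$ is the projection onto the span of the $u_\nu$ with $\nu_i=0$, the operator $e$ is the projection onto $u_0A$, and $[\varphi]u_\nu=u_{\varphi(\nu)}$. Relations (R1)--(R3) follow by evaluating both sides on $u_\nu$. The operator $\beta_j$ sends $u_0$ to $u_0b_j$ and kills the other basis vectors. With $n=\nu_1$, we also have
$$\big(T^2[\psi_1]+T[\psi_2]-T[\psi_3]\big)u_\nu=u_0\big(b_{f_1(n)}b_{f_2(n)}+b_{f_3(n)}-b_{f_4(n)}\big)=0.$$
So (R4) holds as well, and $M$ is a left $R$-module. In this module $\theta(\alpha)u_0=u_0\alpha$ for all $\alpha\in A$. Hence $\theta$ is injective.
\end{proof}

\section{Nilpotent pencils}\label{sec:pencils}

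Let $F=k\langle a,b,c\rangle$ be the free algebra, and let $F_L$ be its component of degree $L$. In this section $A$ denotes a quotient of $F$ by a homogeneous ideal, and $A_+$ denotes the ideal of $A$ generated by $a,b,c$.

\begin{defi}
Let $C$ be a commutative $k$-algebra. A pencil over $C$ is a matrix $Xa+Yb+Zc$, where $X,Y,Z$ are square matrices over $C$ of the same size. It is nilpotent in $A$ if its image, a matrix over $C\otimes_kA$, is nilpotent.
\end{defi}

The next lemma is Higman's linearization trick.

\begin{lemma}\label{lem:linear}
If all pencils over $C$ are nilpotent in $A$, then $1-U$ is invertible for every square matrix $U$ over $C\otimes A_+$. In particular, $C\otimes A_+\subseteq J(C\otimes A)$.
\end{lemma}
\begin{proof}
Suppose that an entry of $1-U$ is written as $r+pq$, where $pq$ is a term of degree at least two and $p,q$ have positive degree. Border the matrix by a new diagonal entry $1$, and apply elementary row and column operations to make the replacement
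$$\begin{pmatrix}r+pq&0\\0&1\end{pmatrix}\longmapsto\begin{pmatrix}r&p\\-q&1\end{pmatrix}.$$
This affects neither invertibility nor the property that the constant term is the identity matrix. After finitely many steps we reach $1-P$ with $P$ a pencil, and this matrix is invertible.
\end{proof}

Smoktunowicz and Puczy\l owski \cite{SP} found an algebra $B$ without unit such that $B[z]$ is Jacobson radical but not nil. We need a recursively presented example, so we give a full construction. The method of placing the relations on aligned blocks and counting coefficients is due to Smoktunowicz \cite{Sm00}. We carry out the count with the following observation.

\begin{lemma}\label{lem:forms}
Let $V$ be a space of forms of degree $L\geq1$ in three commuting variables. If $\dim V>L+1$, then $V$ contains three algebraically independent forms.
\end{lemma}
\begin{proof}
Fix a monomial order, and choose a basis of $V$ with distinct leading monomials. Their exponent vectors lie in $\{\mu\in\N^3\mid\mu_1+\mu_2+\mu_3=L\}$. A line contains at most $L+1$ points of this set, since some coordinate is injective on it. So three of the exponent vectors are not collinear, and hence are linearly independent. Distinct monomials in the three corresponding forms then have distinct leading monomials.
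\end{proof}

\begin{lemma}\label{lem:SP}
Let $k$ be a finitely generated field. There is a recursively presented algebra $A$ such that $J(A[z])$ is not nil.
\end{lemma}
\begin{proof}
List all pencils over $k[z]$ effectively as $P_1,P_2,\dotsc$. Let $n_i\geq1$ be the maximum of the size of $P_i$ and its degree in $z$. Define
$$L_0=1,\qquad q_i=8n_i^3L_{i-1},\qquad L_i=q_iL_{i-1}.$$
Let $\mathfrak a$ be the ideal of $F$ generated by the coefficients, with respect to $z$, of the entries of the matrices $P_i^{2L_i}$. Then $A=F/\mathfrak a$ is recursively presented, and every pencil over $k[z]$ is nilpotent in $A$. By Lemma \ref{lem:linear}, $A_+[z]\subseteq J(A[z])$.

We claim that the pencil $G=t_1a+t_2b+t_3c$ over $k[t_1,t_2,t_3]$ is not nilpotent in $A$. Let $E_i\subseteq F_{L_i}$ be the span of the coefficients of the entries of $P_i^{L_i}$. Then
$$\dim E_i\leq n_i^2(n_iL_i+1)\leq2n_i^3L_i.$$
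Identify $F_{L_i}$ with $F_{L_{i-1}}^{\otimes q_i}$, and define spaces of linear functionals $\Lambda_i\subseteq F_{L_i}^*$ by
$$\Lambda_0=F_1^*,\qquad\Lambda_i=\{\lambda\in\Lambda_{i-1}^{\otimes q_i}\mid\lambda(E_i)=0\}.$$

Every $\lambda\in\Lambda_i$ kills $\mathfrak a\cap F_{L_i}$. Indeed, this space is spanned by elements $wrw'$, where $w,w'$ are words and $r$ is a coefficient of an entry of $P_j^{2L_j}$ for some $1\leq j<i$. Choose $0\leq h<L_j$ such that $L_j$ divides $h+\deg w$. From $P_j^{2L_j}=P_j^hP_j^{L_j}P_j^{L_j-h}$ we get $r\in F_hE_jF_{L_j-h}$. Therefore $wrw'\in F_{pL_j}E_jF_{p'L_j}$ for some $p,p'\geq0$. Since $\Lambda_i$ is contained in a tensor power of $\Lambda_j$, and $\Lambda_j$ kills $E_j$, we have $\lambda(wrw')=0$.

Now let $V_i=\{\lambda(G^{L_i})\mid\lambda\in\Lambda_i\}$, a space of forms of degree $L_i$ in $t_1,t_2,t_3$. We show by induction that $V_i$ contains three algebraically independent forms. For $i=0$ we take $t_1,t_2,t_3$. For $i\geq1$, the map $\lambda\mapsto\lambda(G^{L_i})$ sends $\Lambda_{i-1}^{\otimes q_i}$ onto the span of all products of $q_i$ elements of $V_{i-1}$. By the induction hypothesis, this span has dimension at least
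$$\binom{q_i+2}{2}>\frac{q_i^2}{2}=4n_i^3L_i.$$
The subspace $V_i$ has codimension at most $\dim E_i$ in it. Hence $\dim V_i>2n_i^3L_i\geq L_i+1$, and Lemma \ref{lem:forms} completes the induction. In particular $V_i\neq0$, so some coefficient of $G^{L_i}$ lies outside $\mathfrak a$. Since $L_i\to\infty$, the claim follows.

The element $1-a-zb$ is invertible in $A[z]$. Put
$$U=(1-a-zb)^{-1}c\in A_+[z]\subseteq J(A[z]).$$
Suppose that $U$ is nilpotent. Then $1-(a+zb+tc)=(1-a-zb)(1-tU)$ is invertible in $A[z,t]$. As $a+zb+tc$ is homogeneous of degree one for the grading of $A$, it must be nilpotent. But its powers have the same coefficients as the powers of $G$, which contradicts the claim.
\end{proof}

For Theorem \ref{thm:limits} we use Golod's construction \cite{Go}, which is effective as it stands.

\begin{lemma}\label{lem:golod}
Over every field $k$ there is a recursively presented algebra $A$ such that $A_+$ is not nilpotent, but every square matrix over $A_+[z]$ is nilpotent.
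\end{lemma}
\begin{proof}
For $i\geq1$, let $G_i$ be the generic pencil of size $i$, whose coefficients are $3i^2$ commuting indeterminates. Let $m_i$ be the least integer $m\geq2$ with $i^2(m+1)^{3i^2}<2^{m-i-1}$. Define $A$ by setting to zero all the coefficients of the entries of $G_i^{m_i}$, for all $i$. These relations have integer coefficients and can be listed effectively. Those coming from $G_i$ have degree $m_i$, and their number $\rho_i$ satisfies $\rho_i2^{-m_i}<2^{-i-1}$.

The Golod--Shafarevich theorem (see \cite{Er}) states that such a three-generator algebra is infinite-dimensional if $1-3\tau+\sum_i\rho_i\tau^{m_i}<0$ for some $0<\tau<1$. This holds for $\tau=1/2$, so $A_+$ is not nilpotent.

By specialization, every pencil over $k[z,t]$ is nilpotent in $A$. If $U$ is a square matrix over $A_+[z]$, then $1-tU$ is invertible over $A[z,t]$ by Lemma \ref{lem:linear}. Hence $U$ is nilpotent.
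\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{lemma}\label{lem:homog}
Let $R$ be a finitely presented $k$-algebra. There are a quadratic $k$-algebra $S$, a central element $z\in S$ and a homomorphism $\eta:S\to R[z]$ with $\eta(z)=z$, such that for every ideal $K$ of $R[z]$ the ideal $K'=z\,\eta^{-1}(K)$ of $S$ has the following properties:
\begin{enumerate}
\item If $U\in K$, then $z^mU\in\eta(K')$ for all large $m$.
\item If $K$ is nil, then $K'$ is nil.
\item If $K\subseteq J(R[z])$, then $K'\subseteq J(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By adding generators for the subwords of the relations, we may present $R$ with generators $\xi_1,\dotsc,\xi_n$ and finitely many relations $p_2+p_1+p_0=0$, where $p_j$ is homogeneous of degree $j$. Let $S$ have generators $X_1,\dotsc,X_n,z$ and relations
$$zX_i=X_iz,\qquad p_2(X)+p_1(X)z+p_0z^2=0.$$
Define $\eta(X_i)=\xi_iz$. This map extends to an isomorphism $S[z^{-1}]\cong R[z,z^{-1}]$, with inverse $\xi_i\mapsto X_iz^{-1}$. It follows that every element of $\ker\eta$ is killed by a power of $z$, and that (1) holds.

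For (2), let $u=zs$ with $\eta(s)\in K$. Then $\eta(s^m)=0$ for some $m$, so $z^Ns^m=0$ for some $N$, and $u^{m+N}=0$.

For (3), it suffices to show that $1-u$ has a right inverse for each $u\in K'$. Write $u=u_1+\dotsb+u_l$, where $u_j\in zS$ is homogeneous of degree $j$. Define $w_m=0$ for $m<0$, $w_0=1$, and
$$w_m=u_1w_{m-1}+\dotsb+u_lw_{m-l}\qquad(m\geq1).$$
Then $\eta(w_m)\in Rz^m$, and $\sum_m\eta(w_m)$ is the inverse of $1-\eta(u)$ in $R[[z]]$. Since $1-\eta(u)$ is already invertible in $R[z]$, there is $m_0\geq1$ such that $\eta(w_m)=0$ for all $m\geq m_0$. Choose $N$ with $z^Nw_{m'}=0$ for $m_0\leq m'<m_0+l$.

By the recursion, for $m\geq m_0+l$ the element $w_m$ is a sum of terms $u_{j_1}\dotsm u_{j_p}w_{m'}$ with $m_0\leq m'<m_0+l$ and $p\geq(m-m_0-l)/l$. Each $u_j$ is divisible by $z$, so $w_m=0$ for all large $m$. The finite sum $\sum_mw_m$ is the required inverse.
\end{proof}

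We can now put the pieces together.

\begin{customthm}{\ref{thm:main}}
Let $D$ be a division algebra of finite dimension over its center $k$. The following are equivalent:
\begin{enumerate}
\item The field $k$ has infinite transcendence degree over its prime field.
\item The Nullstellensatz holds in every finitely presented $D$-algebra.
\item The Jacobson radical of every finitely presented $D$-algebra is nil.
\item The Jacobson radical of every quadratic $D$-algebra is nil.
\end{enumerate}
\end{customthm}

\begin{proof}
$(1)\Rightarrow(2)$. Let $R$ be a finitely presented $D$-algebra. It is also finitely presented over $k$. Let $I=Rh_1+\dotsb+Rh_s$.

Let $f\in\rad(I)$, and suppose that $fv\neq0$ for some $(M,v)\in\V(I)$. As $M$ is simple, there is $a\in R$ with $afv=v$. Then $v=(af)^Nv\in\sum_jI(af)^jv=Iv=0$ for a suitable $N$, a contradiction. Thus $\rad(I)\subseteq\I(\V(I))$.

Conversely, let $f\in\I(\V(I))$ and $a\in R$, and put $g=af$. Every maximal left ideal containing $I$ contains $g$. Therefore
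\begin{equation}\label{eq:comax}
I+R(1-bg)=R\qquad\text{for all }b\in R.
\end{equation}
Write $R=k\otimes_{k_1}R_1$, where $k_1\subseteq k$ is a finitely generated field and $R_1$ is a $k_1$-algebra containing $g$ and the $h_i$. By (1), there is $t\in k$ transcendental over $k_1$. By (\ref{eq:comax}), $1=\sum_ir_ih_i+r(1-tg)$ with $r_i,r\in R$. Apply a $k_1(t)$-linear projection $k\to k_1(t)$ to the first tensor factor, and clear denominators. We obtain an identity in $R_1[t]$ of the form
$$p(t)=\sum_ir_i(t)h_i+r(t)(1-tg),\qquad 0\neq p\in k_1[t].$$

Let $d$ exceed the degrees of $p$, $r$ and the $r_i$, and apply the additive map $\sum_jc_jt^j\mapsto\sum_jc_jg^{d-j}$ to this identity. The last summand is sent to zero. Hence the left ideal $L=\sum_{j\geq0}Ig^j$ contains the value at $g$ of a nonzero polynomial over $k_1$. After scaling, we can write this value as $(1-bg)g^m$ with $b\in k_1[g]$. Multiplying (\ref{eq:comax}) on the right by $g^m$, we get $g^m\in L$. Say $g^m\in\sum_{j\leq l}Ig^j$. This sum is a left ideal, so it also contains $g^N$ for $N=m+l+1$. Thus $f\in\rad(I)$.

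$(2)\Rightarrow(3)$. Take $I=0$, and $a=1$ in the definition of $\rad(I)$.

$(3)\Rightarrow(4)$. This is clear.

$(4)\Rightarrow(1)$. Suppose that (1) fails, so that $k$ is algebraic over a finitely generated subfield $k_0$. By Lemma \ref{lem:SP}, there are a recursively presented $k_0$-algebra $A$ and an element $U\in J(A[z])$ that is not nilpotent. By Theorem \ref{thm:corner}, $A=eRe$ for a finitely presented $k_0$-algebra $R$. Since $A[z]=eR[z]e$, Lemma \ref{lem:radical} gives $U\in J(R[z])$.

Apply Lemma \ref{lem:homog} with $K=J(R[z])$. We get a quadratic $k_0$-algebra $S$ and an element $u\in J(S)$ with $\eta(u)=z^mU$ for some $m$. In particular, $u$ is not nilpotent.

Every finite subset of $D$ lies in a finite-dimensional $k_0$-subalgebra. Indeed, fix a $k$-basis of $D$ containing $1$. The structure constants and the coordinates of the given elements generate a finite extension of $k_0$, and we take the span of the basis over this extension. By Lemma \ref{lem:radical}, $u$ lies in the Jacobson radical of the quadratic $D$-algebra $D\otimes_{k_0}S$. So (4) fails.
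\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
(1) Let $A$ be as in Lemma \ref{lem:golod}, and write $A=eRe$ with $R$ finitely presented. Let $K$ be the ideal of $R[z]$ generated by $A_+$. An element of $K$ has the form $\rho Y\sigma$, where $\rho$ is a row and $\sigma$ is a column over $R[z]$, and $Y$ is a diagonal matrix over $A_+$. The matrix $Y\sigma\rho e$ has entries in $A_+[z]$, so it is nilpotent. Since
$$(\rho Y\sigma)^{m+1}=\rho\,(Y\sigma\rho e)^m\,Y\sigma,$$
the ideal $K$ is nil. By Lemma \ref{lem:homog}, $K'$ is a nil ideal of the quadratic algebra $S$. For large $m$, it contains three elements that $\eta$ sends to $z^ma$, $z^mb$ and $z^mc$. They generate a subring that is not nilpotent, because $A_+$ is not nilpotent.

(2) Let $A$ be the $k_0$-algebra with generators $p_n$ and $q_{n,j}$, for $n,j\in\N$, and the following monomial relations. First, a word is zero unless it is a subword of a power of $p_nq_{n,j}$ for some pair $(n,j)$. Second, $(p_nq_{n,j})^m=0$ whenever $m\geq1$ and the $n$-th machine halts on the input $j$ within $m$ steps. This presentation is recursive.

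Suppose that the $n$-th machine halts on every input. For any finite set of generators, the nonzero words in them that involve $p_n$ have bounded length. So $p_n$ generates a locally nilpotent ideal of $D\otimes A$, and $p_n\in J(D\otimes A)$.

Suppose that it does not halt on the input $j$. Send $p_n$ and $q_{n,j}$ to the matrix units $E_{12}$ and $E_{21}$, and all the other generators to zero. This defines a surjection $D\otimes A\to M_2(D)$ that does not kill $p_n$. So $p_n\notin J(D\otimes A)$.

Finally, let $\theta:A\to eRe$ be the isomorphism constructed in Section \ref{sec:corners}, and put $r_n=\theta(p_n)$. By Lemma \ref{lem:normal}, $r_n=Ty_1^{j}e$ for an exponent $j$ computable from $n$. Since $e(D\otimes R)e\cong D\otimes A$, the result follows from Lemma \ref{lem:radical}.
\end{proof}

All our counterexamples have zero divisors, and our methods leave open the following question: Is there a finitely presented domain over $\Q$ whose Jacobson radical is nonzero?

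\end{document}
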